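\documentclass[10pt, leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\L}{\mathrm{L}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\C}{\mathrm{C}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sym}{\mathrm{sym}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\numberwithin{equation}{section}

\title[Stokes flows with scalar viscosity]{Stokes flows with scalar viscosity: \\ Failure of the theorems of De Giorgi--Nash and Uhlenbeck}
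\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the two classical regularity theorems for elliptic equations with a scalar diffusion coefficient fail for incompressible flows. For $d \geq 3$ and every $p > 2d/(d-2)$ we construct a viscosity with only two values for which the Stokes system has a weak solution outside $\L^p_{\loc}$. Hence the bound $1/d$ in the range $\lvert 1/p - 1/2 \rvert < 1/d$, which non-local $\L^p$-extrapolation provides for the Stokes resolvent, is optimal already for mixtures of two Newtonian fluids. For $d \geq 6$ we construct a smooth, uniformly elliptic viscosity law, depending only on the modulus of the symmetric gradient, that admits a flow with discontinuous gradient. Both results have versions for the full gradient, in which the pressure is the only source of irregularity.
\end{abstract}
\maketitle

\section{Introduction}

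\noindent The slow steady motion of a viscous incompressible fluid is described by
\begin{align}
\label{Eq: Stokes}
 - \dv (\nu \, \cE u) + \nabla \pi = 0, \qquad \dv u = 0.
\end{align}
The viscosity $\nu$ is a positive scalar. In a mixture it is a discontinuous function of the position, and in a generalized Newtonian fluid it is a function of the shear rate $\lvert \cE u \rvert$. The physical choice of $\cE u$ is the symmetric gradient $D u = \frac12 (\nabla u + (\nabla u)^{\top})$. Throughout, $\cE$ stands for either $D$ or $\nabla$, and a weak solution is a distributional solution $(u , \pi) \in \H^1_{\loc} \times \L^2_{\loc}$.

The case $\cE = \nabla$ isolates the effect of the pressure. If the pressure and the constraint are removed, then solutions are H\"older continuous for every measurable $\nu(x)$ between two positive constants, by the theorem of De Giorgi and Nash~\cite{DG1, Nash}. For elliptic laws $\nu(\lvert \nabla u \rvert)$ they have H\"older continuous gradients, by the theorem of Uhlenbeck~\cite{Uhl, DSV}. Both theorems hold in all dimensions. The pressure makes the problem non-local. This alone is no obstacle to regularity, as integrodifferential operators with real measurable kernels show~\cite{Kass}. We ask whether the two theorems hold for~\eqref{Eq: Stokes}.

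For linear problems, $\L^p$-extrapolation gives a partial substitute. Tolksdorf~\cite{T1} adapted the extrapolation theorem of Shen~\cite{Shen} to non-local operators and applied it to integrodifferential operators, which served as a model for the Stokes operator. He treated the Stokes operator itself in~\cite{T2}; see~\cite{Haardt, HT} for further developments. Let $A$ be the operator on $\L^2_{\sigma}(\IR^d)$ associated with the form $\int \nu \, \cE u : \overline{\cE v} \, \d x$ on solenoidal $\H^1$-fields. A special case of~\cite[Thms.~1.3 and~1.5]{T2} is the following.

\begin{theorem}[Tolksdorf]
\label{Thm: Known}
Let $d \geq 2$, let $\nu$ be measurable and bounded between positive constants, and let $\lvert 1/p - 1/2 \rvert < 1/d$. Then
\begin{align*}
 \| \lambda (\lambda + A)^{-1} f \|_{\L^p} \leq C \| f \|_{\L^p} \qquad (\lambda > 0 , \ f \in \L^2_{\sigma}(\IR^d) \cap \L^p_{\sigma}(\IR^d)),
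\end{align*}
and $A$ has maximal regularity on $\L^p_{\sigma}(\IR^d)$.
\end{theorem}

The proof works for complex tensor-valued coefficients and does not use that $\nu$ is a real scalar. For elliptic operators, the examples that limit the range of $p$ require tensor-valued or complex coefficients~\cite{DG2, Davies, Frehse}, while real scalar coefficients allow all $p$. One might therefore hope for a larger range in Theorem~\ref{Thm: Known}. Our first two results exclude this.

\begin{theorem}
\label{Thm: De Giorgi}
Let $d \geq 3$ and $2d/(d-2) < p < \infty$. There exist $K > 1$, a measurable function $\nu : \IR^d \to \{ 1 , K \}$, and a weak solution $(u , \pi)$ of~\eqref{Eq: Stokes} in $\IR^d$ such that $u$ is not $p$-integrable in any neighborhood of the origin.
\end{theorem}

In particular, a three-dimensional Stokes flow with locally finite dissipation and two-valued viscosity can be unbounded. The exponent is sharp by Sobolev's embedding.

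\begin{theorem}
\label{Thm: Resolvent}
Let $d \geq 3$ and let $1 < p < \infty$ satisfy $\lvert 1/p - 1/2 \rvert > 1/d$. There exist $K > 1$ and a measurable function $\nu : \IR^d \to \{ 1 , K \}$ such that for no $\lambda \in \IC \setminus (- \infty , 0]$ the operator $(\lambda + A)^{-1}$ is bounded with respect to the $\L^p$-norm.
\end{theorem}

We turn to viscosities $\nu(\lvert \cE u \rvert)$. Here $\C^{1 , \alpha}$-regularity is known in the plane~\cite{KMS}, and partial regularity is known in higher dimensions~\cite{GM, FS}. Singular solutions of smooth elliptic systems go back to Ne\v{c}as~\cite{Necas}, see also~\cite{SY, MS}, but their nonlinearities are not radial. To our knowledge, the analogue of Uhlenbeck's theorem for~\eqref{Eq: Stokes} had not been decided in any dimension $d \geq 3$. It is false in high dimensions.

\begin{theorem}
\label{Thm: Uhlenbeck}
Let $d \geq 6$ if $\cE = D$ and $d \geq 10$ if $\cE = \nabla$. Let $1 < p < \infty$ and $0 < \tau < 1$. There exists a positive function $\nu \in \C^{\infty}(0 , \infty)$ with
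\begin{align*}
 (s \nu(s))^{\prime} > 0 \quad (s > 0) \qquad \text{and} \qquad \nu(s) = s^{p - 2} \quad (\lvert s - 1 \rvert \geq \tau)
\end{align*}
such that the system
\begin{align}
\label{Eq: Nonlinear}
 - \dv \big( \nu(\lvert \cE u \rvert) \, \cE u \big) + \nabla \pi = 0, \qquad \dv u = 0
\end{align}
has a weak solution in $\IR^d$ with the following properties. The velocity $u$ is Lipschitz continuous and $1 - \tau < \lvert \cE u \rvert < 1 + \tau$. In every neighborhood of the origin, $\lvert \cE u \rvert$ has no continuous representative and $\pi$ is unbounded.
\end{theorem}

For $p = 2$ the system is smooth and uniformly elliptic, and $u$ minimizes a uniformly convex functional $\int F(\lvert \cE u \rvert) \, \d x$ under compactly supported solenoidal perturbations. The theorem shows that the usual structure conditions of $p$-Stokes type do not imply everywhere regularity. It leaves open the pure power law and the remaining dimensions, among them $d = 3$.

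Theorem~\ref{Thm: De Giorgi} starts from an anisotropic example in the spirit of De Giorgi~\cite{DG2}. We imitate its coefficients by layered mixtures of two fluids. The singularity survives because it corresponds to an eigenvalue of a compact operator. The idea of building arbitrary tensors from materials that support a single stress is due to Milton and Cherkaev~\cite{MC} in elasticity, see also~\cite{CES}. Laminates were used in~\cite{Faraco, AFS} to limit the integrability of gradients for isotropic scalar equations. For Theorem~\ref{Thm: Uhlenbeck} we first construct the flow and then fit the law, as in~\cite{Necas, SY, MS}. The new ingredient is a logarithmic pressure. It allows a non-linear flow of homogeneity one in which shear rate and stress increase together along a single angular variable.

Section~\ref{Sec: Approximation} contains the passage from anisotropic to scalar viscosities. The explicit flows are constructed in Section~\ref{Sec: Flows}, and the three theorems are proved in Section~\ref{Sec: Proofs}.

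\section{An approximation theorem for anisotropic viscosities}
\label{Sec: Approximation}

\noindent Let $d \geq 3$. Let $\cS$ be the space of real trace-free matrices if $\cE = \nabla$, and of real symmetric trace-free matrices if $\cE = D$. We write $(\nabla u)_{ij} = \partial_j u_i$, denote the symmetric part of $e$ by $e^{\sym}$, and put $a \odot b := (a \otimes b)^{\sym}$. By a \emph{form} we mean a non-negative quadratic form on $\cS$, which we identify with its symmetric operator.

For a unit vector $n$ let $W_n \subset \cS$ consist of the matrices $a \otimes n$ if $\cE = \nabla$, and $a \odot n$ if $\cE = D$, where $a \perp n$. A matrix $\xi \in \cS$ is orthogonal to $W_n$ if and only if $n$ is an eigenvector of $\xi$. The \emph{laminate} of two forms $q_1 , q_2$ with normal $n$ and proportion $\theta \in (0 , 1)$ is the form
\begin{align}
\label{Eq: Laminate}
 e \mapsto \inf_{w \in W_n} \big\{ \theta q_1 (e + (1 - \theta) w) + (1 - \theta) q_2 (e - \theta w) \big\}.
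\end{align}
Let $\cG_M$ be the set of forms obtained from $M^{-1} \lvert e \rvert^2$ and $M \lvert e \rvert^2$ by finitely many laminations. By convexity, all of them lie between these two forms. With the coordinate vectors $\mathbf{e}_i$ put
\begin{align*}
 q_0 (e) := \sum_{i = 1}^3 \dist (e , W_{\mathbf{e}_i})^2.
\end{align*}
This form is positive definite, since a matrix in $W_{\mathbf{e}_i}$ vanishes outside its $i$th row and column.

\begin{lemma}
\label{Lem: Density}
Let $q$ be a form that depends only on $e^{\sym}$ and let $\eps > 0$. Then $\dist (q + \eps q_0 , \cG_M) \to 0$ as $M \to \infty$.
\end{lemma}

\begin{proof}
Let $\cK$ be the set of forms $q$ such that $\dist(t q , \cG_M) \to 0$ for every $t > 0$. It is a closed cone and contains $0$. Write $q^{[n]} (e) := \inf_{w \in W_n} q(e + w)$. If $q_1$ is positive definite, $\theta_j \to 0$, and $q_{2 , j} \to q_2$, then
\begin{align}
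\label{Eq: Thin layers}
 \text{the laminate of $q_1 / \theta_j$ and $q_{2 , j}$ with proportion $\theta_j$ tends to $q_1^{[n]} + q_2$,}
\end{align}
because the minimizers in~\eqref{Eq: Laminate} stay bounded.

\emph{Step 1: Operations that preserve $\cK$.} Apply~\eqref{Eq: Thin layers} with $q_1 = t \lvert \cdot \rvert^2$ and $\theta = t / M$. This shows that $\cK$ is stable under adding positive multiples of $\dist(\cdot , W_n)^2$, and hence of $q_0$.

Lamination is continuous at pairs of positive definite forms. Moreover, the laminate of $q_1 + \eps q_0$ and $q_2 + \eps q_0$ decreases to that of $q_1$ and $q_2$ as $\eps \to 0$. Thus $\cK$ is stable under lamination. Laminating with $0$ shows that $q \in \cK$ implies $q^{[n]} \in \cK$. Finally, apply~\eqref{Eq: Thin layers} to $q_1 + \eps q_0$ and let $\eps \to 0$. This gives
\begin{align}
\label{Eq: Addition}
 q_1^{[n]} + q_2 \in \cK \qquad (q_1 , q_2 \in \cK).
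\end{align}

\emph{Step 2: Uniaxial forms.} For a unit vector $m$ put $\xi_m := m \otimes m - \Id / d$. Let $Y$ be the sum of the spaces $W_n$ with $n = m$ or $n \perp m$; finitely many of them suffice to span it. A matrix in $Y^{\perp}$ has all these $n$ as eigenvectors, so $Y^{\perp} = \IR \xi_m$. By Step~1 the form $\inf_{w \in Y} q_0(e + w)$ belongs to $\cK$. It is a positive multiple of $(\xi_m : e)^2$.

\emph{Step 3: Forms of rank one.} Suppose that $\xi \in \cS$ is symmetric and $(\xi : e)^2 \in \cK$. We claim that $\xi + t \xi_m$ has the same property for all $t \in \IR$ and all $m$. We may assume $\xi \neq 0$ and $t \neq 0$. As $\cK$ is closed, we may also assume that $m$ is not an eigenvector of $\xi$.

Then $\xi$ and $\xi_m$ do not commute. Hence $\xi - t \xi_m$ has an eigenvector $n$ that is not an eigenvector of $\xi$. The functionals $w \mapsto \xi : w$ and $w \mapsto t \xi_m : w$ therefore agree on $W_n$ and do not vanish identically there. The laminate of $(\xi : e)^2$ and $(t \xi_m : e)^2$ with proportion $1/2$ is
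\begin{align*}
 \inf_{s \in \IR} \big\{ \tfrac12 (\xi : e + s)^2 + \tfrac12 (t \xi_m : e - s)^2 \big\} = \tfrac14 \big( (\xi + t \xi_m) : e \big)^2,
\end{align*}
which proves the claim. The matrices $\xi_m$ span the symmetric trace-free matrices. Thus $(\xi : e)^2 \in \cK$ for every symmetric $\xi \in \cS$.

\emph{Step 4: Conclusion.} If $n$ is an eigenvector of $\xi$, then the form $(\xi : e)^2$ is unchanged by $q \mapsto q^{[n]}$. By~\eqref{Eq: Addition}, all finite sums of such forms belong to $\cK$. This includes $q$, and Step~1 completes the proof.
\end{proof}

We call a measurable field of forms $C$ on $\IR^d$ \emph{admissible} if, for some $\Lambda \geq 1$ and almost every $x$,
\begin{align*}
 C (2 x) = C(x) \qquad \text{and} \qquad \Lambda^{-1} \lvert e^{\sym} \rvert^2 \leq C(x) e : e \leq \Lambda \lvert e \rvert^2 \quad (e \in \cS).
\end{align*}
Let $B$ be the unit ball, $\cV := \{ g \in \H^1 (B ; \IC^d) : \dv g = 0 \}$, and $\cV_0 := \cV \cap \H^1_0$. A \emph{$C$-solution} is a function $u \in \cV$ with $\int_B C \cE u : \overline{\cE v} \, \d x = 0$ for all $v \in \cV_0$. Then $\dv (C \cE u) = \nabla \pi$ for some $\pi$ with $\| \pi \|_{\L^2(B)} \lesssim \| \nabla u \|_{\L^2(B)}$, see~\cite[Ch.~III]{Galdi}. By Korn's inequality and the Lax--Milgram lemma, each $g \in \cV$ determines a unique $C$-solution $P_C g \in g + \cV_0$. Define
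\begin{align*}
 T_C : \cV \to \cV, \qquad [T_C g] (x) := [P_C g] (x / 2).
\end{align*}
The norms of $P_C$ and $T_C$ are bounded in terms of $d$ and $\Lambda$. We say that $C$ is \emph{$p$-singular} if $T_C$ has an eigenvalue of modulus larger than $2^{d / p}$.

We write $C_j \rightsquigarrow C$ if all these fields are admissible with a common $\Lambda$ and if, along every subsequence, weak $\H^1(B)$-limits of $C_j$-solutions are $C$-solutions. Given the common $\Lambda$, this holds if $C_j \to C$ almost everywhere.

\begin{lemma}
\label{Lem: Stability}
If $C_j \rightsquigarrow C$ and $C$ is $p$-singular, then $C_j$ is $p$-singular for all large $j$.
\end{lemma}

\begin{proof}
Let $u_j$ be solutions for any admissible fields $C_j$ with a common $\Lambda$, and suppose $u_j \rightharpoonup 0$ in $\cV$. Test the equations with $\eta^2 u_j$, where $\eta \in \C_c^{\infty}(B)$ equals one on $\frac12 B$. The stresses and pressures are bounded in $\L^2(B)$, and $u_j \to 0$ in $\L^2(B)$. Hence $\eta D u_j \to 0$ in $\L^2$, and Korn's inequality for $\eta u_j$ gives $u_j \to 0$ in $\H^1(\frac12 B)$. In particular, each $T_C$ is compact.

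Write $T := T_C$ and $T_j := T_{C_j}$. If $g_j \rightharpoonup g$, then $P_{C_j} g_j \rightharpoonup P_C g$ and so $T_j g_j \rightharpoonup T g$. If $g = 0$, the convergence $T_j g_j \to 0$ is strong by the first paragraph.

Let $\lambda$ be an eigenvalue of $T$ with $\lvert \lambda \rvert > 2^{d / p}$. Choose a closed disc $\mathcal{D} \subset \{ \lvert \zeta \rvert > 2^{d / p} \}$ centered at $\lambda$ whose boundary lies in the resolvent set of $T$. Suppose that along a subsequence $T_j$ has no spectrum in $\mathcal{D}$. We claim that $(\zeta - T_j)^{-1}$ is uniformly bounded for $\zeta \in \partial \mathcal{D}$. Otherwise, after passing to a further subsequence, there are $\zeta_j \to \zeta \in \partial \mathcal{D}$ and unit vectors $g_j \rightharpoonup g$ with $(\zeta_j - T_j) g_j \to 0$. Then $(\zeta - T) g = 0$, so $g = 0$. It follows that $T_j g_j \to 0$ and $g_j \to 0$ strongly, a contradiction.

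By the maximum principle, $(\lambda - T_j)^{-1}$ is uniformly bounded. For $f \in \cV$, a weak accumulation point $g$ of $(\lambda - T_j)^{-1} f$ solves $(\lambda - T) g = f$. Thus $\lambda - T$ is surjective, which contradicts the Fredholm alternative.
\end{proof}

Let $\Omega := \{ 1 / 2 < \lvert x \rvert < 1 \}$. Every modification of a field on $\Omega$ is understood to be repeated on all sets $2^i \Omega$, $i \in \mathbb{Z}$. The next lemma is Tartar's argument for layered media~\cite{Tartar}, adapted to the Stokes system.

\begin{lemma}
\label{Lem: Layers}
Let $C$ be admissible. Suppose that on an open set $U \subset \Omega$ it equals the laminate $q$ of positive definite forms $q_1 , q_2$ with normal $n$ and proportion $\theta$. Define $C_j$ by modifying $C$ on $U$: put $C_j(x) := q_1$ if the fractional part of $j x \cdot n$ is less than $\theta$, and $C_j(x) := q_2$ otherwise. Then $C_j \rightsquigarrow C$.
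\end{lemma}

\begin{proof}
Let $u_j \rightharpoonup u$ be $C_j$-solutions with pressures $\pi_j$, and assume without loss of generality that $\sigma_j := C_j \cE u_j \rightharpoonup \sigma$ in $\L^2(B)$. It suffices to prove $\sigma = C \cE u$. Outside the dilates of $U$ this is clear, and by scaling we only need to consider $U$.

Let $\Pi$ be the orthogonal projection onto $W_n$, and let $G$ be the weak limit of
\begin{align*}
 G_j := \Pi \sigma_j + (1 - \Pi) \cE u_j.
\end{align*}
Call a direction tangential if it is orthogonal to $n$. The entries of $\Pi \sigma_j$ are given by the tangential components of $\sigma_j n$. By the equation, their derivatives in the direction $n$ are sums of tangential derivatives of entries of $\sigma_j$ and of $\pi_j$. Since $\dv u_j = 0$, the entries of $(1 - \Pi) \cE u_j$ are linear combinations of tangential derivatives of $u_j$. Altogether, $\partial_n G_j$ is a sum of tangential derivatives of functions that are bounded in $\L^2$.

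Work in a cube in $U$ with one edge parallel to $n$. The integral of $G_j$ against a test function of the tangential variables is bounded in $\H^1$ as a function of $x \cdot n$, and so it converges strongly in $\L^2$. If $\chi_j$ is the indicator function of the layers filled with $q_1$, we infer $\chi_j G_j \rightharpoonup \theta G$.

The maps $K_i := \Pi q_i + 1 - \Pi$ are invertible on $\cS$, and $\cE u_j = \chi_j K_1^{-1} G_j + (1 - \chi_j) K_2^{-1} G_j$. With $e_i := K_i^{-1} G$ we obtain
\begin{align*}
 \cE u = \theta e_1 + (1 - \theta) e_2 \qquad \text{and} \qquad \sigma = \theta q_1 e_1 + (1 - \theta) q_2 e_2.
\end{align*}
Moreover, $(1 - \Pi)(e_1 - e_2) = 0$ and $\Pi (q_1 e_1 - q_2 e_2) = 0$. These are the Euler--Lagrange equations of~\eqref{Eq: Laminate}, so that $\sigma = q \cE u$.
\end{proof}

\begin{proposition}
\label{Prop: Approximation}
Suppose there is an admissible $p$-singular field $C$ that is continuous on $\overline{\Omega}$ and whose values depend only on $e^{\sym}$. Then there are $K > 1$ and a function $\nu : \IR^d \to \{ 1 , K \}$ such that $\nu \Id$ is admissible and $p$-singular, and $\nu = 1$ on some annulus $\{ r_0 < \lvert x \rvert < 1 \}$.
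\end{proposition}

\begin{proof}
We modify $C$ finitely often and preserve $p$-singularity at each step by Lemma~\ref{Lem: Stability}. First replace $C$ by $C + \eps q_0$ for small $\eps$. Next approximate this field uniformly by one that takes finitely many values $C(x_i) + \eps q_0$, on open sets that cover $\Omega$ up to a null set. By Lemma~\ref{Lem: Density}, these positive definite values can be replaced by elements of $\cG_M$ for one large $M$.

Now remove the laminations one at a time by Lemma~\ref{Lem: Layers}. Each step replaces one open set by two, up to a null set, on which the field is given by the two constituents of the laminate. After finitely many steps only the scalar values $M^{-1}$ and $M$ remain. Finally, change the field to $M^{-1}$ on $\{ r_0 < \lvert x \rvert < 1 \}$ with $r_0$ close to one, and multiply it by $M$.
\end{proof}

\section{Construction of homogeneous flows}
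\label{Sec: Flows}

\noindent We begin with the anisotropic example to which Proposition~\ref{Prop: Approximation} will be applied.

\begin{proposition}
\label{Prop: Anisotropic}
Let $d \geq 3$ and $- (d - 2) / 2 < \beta < 0$. There is an admissible field $C$, homogeneous of degree zero and smooth away from the origin, whose values depend only on $e^{\sym}$ and which has a non-zero $C$-solution that is homogeneous of degree $\beta$.
\end{proposition}

\begin{proof}
Put $r := \lvert x \rvert$, $\omega := x / r$, $z := \omega_d$, $b := \mathbf{e}_d - z \omega = r \nabla z$, and $\kappa := \beta + d - 2 > 0$. The symmetric trace-free matrices
\begin{align*}
 E_1 := d \, \omega \otimes \omega - \Id, \qquad E_2 := \omega \odot b, \qquad E_3 := b \otimes b - \frac{1 - z^2}{d - 1} (\Id - \omega \otimes \omega)
\end{align*}
are mutually orthogonal, with $\lvert E_1 \rvert^2 = d (d - 1)$ and $\lvert E_2 \rvert^2 = (1 - z^2) / 2$. The field $u := r^{\beta} ((\kappa + 1) \mathbf{e}_d - \beta z \omega)$ satisfies
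\begin{align*}
 D u = \beta r^{\beta - 1} (z E_1 + \kappa E_2).
\end{align*}
So $u \in \cV$, and $D u$ vanishes nowhere. We look for a stress $\sigma = \beta r^{\beta - 1} (P E_1 + Q E_2 + R E_3)$, where $P$, $Q$, and $R$ are polynomials in $z$. For any $t \in \IR$ and any $R$, the choice
\begin{align*}
 P := z + t \kappa z (1 - z^2), \qquad Q := \kappa - 2 t d (d - 1) z^2
\end{align*}
gives $\sigma : D u = \lvert D u \rvert^2$. Up to the gradient of $\beta r^{\beta - 1} P$, one computes $\dv \sigma = \beta r^{\beta - 2} (U \omega + V b)$ with
\begin{align*}
 U &= d \kappa P + \tfrac12 \big( (1 - z^2) Q^{\prime} - (d - 1) z Q \big), \\
 V &= \tfrac{\kappa + 1}{2} Q + \tfrac{d - 2}{d - 1} \big( (1 - z^2) R^{\prime} - (d + 1) z R \big).
\end{align*}
This is the gradient of $\beta r^{\beta - 1} U / (\beta - 1)$ provided that $U^{\prime} = (\beta - 1) V$.

Let $\varpi := (1 - z^2)^{(d - 1) / 2}$. The map
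\begin{align*}
 R \mapsto (1 - z^2) R^{\prime} - (d + 1) z R = \varpi^{-1} ((1 - z^2) \varpi R)^{\prime}
\end{align*}
raises the degree of a polynomial by exactly one. Its range thus consists of all polynomials $f$ with $\int_{-1}^1 f \varpi \, \d z = 0$. After an integration by parts, we see that a suitable $R$ exists if and only if
\begin{align*}
 \int_{-1}^1 \Big( d P^{\prime} - \frac{\beta}{2} Q \Big) \varpi \, \d z = 0.
\end{align*}
The left-hand side is affine in $t$ with slope $d (d - 1) (2 \beta + d - 2) \int_{-1}^1 z^2 \varpi \, \d z > 0$, so it vanishes for some $t$.

We obtain $\dv \sigma = \nabla \pi$ with $\sigma$ and $\pi$ homogeneous of degree $\beta - 1 > - d / 2$. The equation therefore holds across the origin as well. Define
\begin{align*}
 C e : e := \frac{(\sigma : e)^2}{\lvert D u \rvert^2} + \lvert e^{\sym} \rvert^2 - \frac{(D u : e)^2}{\lvert D u \rvert^2}.
\end{align*}
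Since $\sigma : D u = \lvert D u \rvert^2$, this form is positive definite on symmetric matrices and satisfies $C \cE u = \sigma$.
\end{proof}

The rest of this section prepares Theorem~\ref{Thm: Uhlenbeck}. We work in $\IR^k \times \IR^k$ with the parameters
\begin{align}
\label{Eq: Parameters}
 (k , \gamma , m_0) := (3 , 1 , \tfrac14) \quad \text{if } \cE = D, \qquad (k , \gamma , m_0) := (5 , \tfrac12 , \tfrac75) \quad \text{if } \cE = \nabla.
\end{align}
For $X = (x , y)$ put $r := \lvert X \rvert$, $J X := (x , - y)$, and from now on $z := (\lvert x \rvert^2 - \lvert y \rvert^2) / r^2$. A function of $z \in [-1 , 1]$ is also regarded as a function on the unit sphere $\IS$ and as a homogeneous function of degree zero. We write $f^{\prime} := \d f / \d z$ and $\dot f := (1 - z^2) f^{\prime}$. Then
\begin{align*}
 x \cdot \nabla_x f = - y \cdot \nabla_y f = \dot f, \qquad \nabla_{\IS} f \cdot \nabla_{\IS} g = 4 \dot f g^{\prime}, \qquad (\Delta_{\IS} + 4 k) f = 4 L f,
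\end{align*}
where $L f := (1 - z^2) f^{\prime \prime} - k z f^{\prime} + k f$. To a function $\varphi(z)$ we associate
\begin{align}
\label{Eq: Ansatz}
 w := 2 \varphi^{\prime}, \qquad u := w J X - \frac{\dot w}{k} X, \qquad a := \frac{u \cdot X}{r^2} = z w - \frac{\dot w}{k} = - \frac{\Delta_{\IS} \varphi}{2 k}.
\end{align}
Direct differentiation shows that $\lvert \cE u \rvert^2$ is a polynomial in $z , w , w^{\prime} , w^{\prime \prime}$, and that
\begin{align}
\label{Eq: Strain}
 \dv u = 0, \qquad J : \cE u = 2 k (w - k^{-2} \ddot w).
\end{align}
The choice $\varphi = z / 2$ gives the linear flow $u = J X$ and $a = z$.

\begin{lemma}
\label{Lem: Reduction}
Let $\mu , \varphi \in \C^{\infty}([-1 , 1])$ and suppose that
\begin{align*}
 \Phi(\mu , \varphi) := \dv_{\IS} (\mu \nabla_{\IS} a) + 4 k \mu a - 2 (1 - \gamma) \nabla_{\IS} \varphi \cdot \nabla_{\IS} \mu
\end{align*}
is constant. Then $\dv (\mu \cE u) = \nabla \pi$ in $\IR^{2 k}$, where $\pi - \frac{\Phi}{2 \gamma} \log r$ is bounded.
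\end{lemma}

\begin{proof}
Let $\sigma := \mu \cE u$. As $u$ is homogeneous of degree one, $(\nabla u) X = u$ and $(\nabla u)^{\top} X = \nabla (r^2 a) - u$. Furthermore, $u \cdot \nabla \mu = 2 w \dot \mu = \nabla_{\IS} \varphi \cdot \nabla_{\IS} \mu$. Since $\sigma$ is trace-free, we find for both choices of $\cE$ that
\begin{align*}
 X \cdot \dv \sigma = \dv (\sigma^{\top} X) = \frac{\Phi}{2 \gamma} \qquad (X \neq 0).
\end{align*}
The field $\dv \sigma$ is equivariant under $\mathrm{O}(k) \times \mathrm{O}(k)$ and homogeneous of degree $-1$. For $\lvert z \rvert < 1$ it therefore has the form $\frac{\Phi}{2 \gamma} \nabla \log r + g(z) \nabla z$. By continuity it is curl-free on the simply connected set $\IR^{2 k} \setminus \{ 0 \}$. Its potential is $\frac{\Phi}{2 \gamma} \log r$ plus a smooth function that is homogeneous of degree zero. The equation extends across the origin because $\sigma$ is bounded and $\pi$ grows at most logarithmically.
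\end{proof}

The next proposition solves the linearization of this equation at the linear flow. Here $s_1$ and $\mu_1 + s_1$ are the first variations of the shear rate and of the modulus of the stress. The crucial point is that both are strictly increasing.

\begin{proposition}
\label{Prop: Profile}
There exist odd functions $w_1 , \mu_1 \in \C^{\infty}([-1 , 1])$ and $c \neq 0$ such that $a_1 := z w_1 - \dot w_1 / k$ and $s_1 := w_1 - \ddot w_1 / k^2$ satisfy
\begin{align}
\label{Eq: Linearized}
 L a_1 + \gamma \dot \mu_1 = c, \qquad s_1^{\prime} > 0, \qquad (\mu_1 + s_1)^{\prime} > 0 \qquad \text{on } [-1 , 1].
\end{align}
\end{proposition}

\begin{proof}
Put $\rho := 1 - z^2$ and $m_1 := m_0 + 5 / 4$. For $0 < \delta \leq \eta$, to be chosen below, let $w_1$ be the odd function with
\begin{align*}
 w_1^{\prime} = h(\rho) := (\rho + \delta)^{1 / 4} (\rho + \eta)^{- m_1}.
\end{align*}
The function $L a_1$ is even. Let $c$ be its value at $z = \pm 1$, and let $\mu_1$ be the odd function with $\mu_1^{\prime} = (c - L a_1) / (\gamma \rho)$. Then $\mu_1$ is smooth and the equation in~\eqref{Eq: Linearized} holds.

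\emph{Step 1: Formulas.} Let $V := \dot w_1 = \rho h$. Inserting $a_1 = z w_1 - V / k$ into $L$ gives
\begin{align}
\label{Eq: La}
 - k \rho L a_1 = \ddot V - 2 (k - 1) z \dot V + k (k - 2) z^2 V - k \rho V.
\end{align}
Introduce $t_1 := \eta / (\rho + \eta)$ and $t_2 := \delta / (\rho + \delta)$. They satisfy $0 < t_2 \leq t_1 \leq 1$ and $\dot t_i = 2 z t_i (1 - t_i)$. With
\begin{align*}
 m := m_0 - m_1 t_1 + \tfrac14 t_2, \qquad \ell := m^2 - m_1 t_1 (1 - t_1) + \tfrac14 t_2 (1 - t_2),
\end{align*}
we have $\dot V = 2 z m V$ and $\ddot V = H V$, where $H := 4 (1 - \rho) \ell + 2 \rho m$. Since $\lvert m \rvert \leq 7 / 5$, we find $H < 9 \leq k^2$. Hence
\begin{align*}
 s_1^{\prime} = h (1 - H / k^2) > 0.
\end{align*}
Together with~\eqref{Eq: La} this yields
\begin{align}
\label{Eq: Stress}
 k \gamma \rho \, (\mu_1 + s_1)^{\prime} = k c + h \, G(\rho , t_1 , t_2),
\end{align}
where $G$ is the polynomial
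\begin{align*}
 G := \Big( 1 - \frac{\gamma \rho}{k} \Big) H + (1 - \rho) \big( k (k - 2) - 4 (k - 1) m \big) - (1 - \gamma) k \rho.
\end{align*}
At $\rho = 0$ we have $t_1 = t_2 = 1$ and $G = k (k + 2)$. Thus $k c = - k (k + 2) h(0) \neq 0$. Put
\begin{align*}
 F(\rho) := \frac{h(\rho)}{h(0)} G = t_1^{m_1} t_2^{- 1 / 4} G.
\end{align*}
By~\eqref{Eq: Stress}, it remains to arrange that $F^{\prime}(0) > 0$ and $F(\rho) > F(0) = k (k + 2)$ for $0 < \rho \leq 1$.

\emph{Step 2: Choice of $\eta$.} For the two sets of parameters in~\eqref{Eq: Parameters},
\begin{align*}
 G(\rho , 0 , 0) = \frac{15 - 10 \rho - \rho^2}{12} \qquad \text{and} \qquad G(\rho , 0 , 0) = \frac{110 - 231 \rho + 126 \rho^2}{250},
\end{align*}
respectively. Both are positive on $[0 , 1]$, the second because $231^2 < 4 \cdot 110 \cdot 126$. Next, $G(0 , t_1 , t_2) = 4 \ell - 4 (k - 1) m + k (k - 2)$. Using $m_0 - m \geq (m_0 + 1) t_1$, we obtain in both cases
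\begin{align*}
 G(0 , t_1 , t_2) - G(0 , 0 , 0) \geq 4 t_1 \big[ (k - 1 - 2 m_0) (m_0 + 1) - m_1 \big] \geq 0.
\end{align*}
Every monomial of $G$ that involves both $\rho$ and some $t_i$ is $O(\eta)$, since $\rho t_i \leq \eta$. Therefore $G(\rho , t_1 , t_2) \geq G(\rho , 0 , 0) - O(\eta)$. We fix $\eta$ so small that $G$ has a positive lower bound that does not depend on $\delta$.

\emph{Step 3: Choice of $\delta$.} Since $t_1 \geq \eta / (1 + \eta)$, there is $t_* \in (0 , 1)$, independent of $\delta$, such that $F > k (k + 2)$ whenever $t_2 \leq t_*$. In the remaining range we use $t_2 \in [t_* , 1]$ as the variable, so that $\rho = \delta (1 - t_2) / t_2$. As $\delta \to 0$, we have $\rho \to 0$ and $t_1 \to 1$ in $\C^1([t_* , 1])$. Hence $F$ converges in this space to
\begin{align*}
 t_2^{- 1 / 4} G(0 , 1 , t_2) = t_2^{- 1 / 4} \Big[ \Big( k + \frac{5 - t_2}{2} \Big) \Big( k + \frac{1 - t_2}{2} \Big) + t_2 (1 - t_2) \Big].
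\end{align*}
The bracket is positive and has derivative $- k - \frac12 - \frac32 t_2 < 0$. For small $\delta$ it follows that $\d F / \d t_2 < 0$ on $[t_* , 1]$. That is, $\d F / \d \rho > 0$ in this range, including $\rho = 0$.
\end{proof}

\section{Proofs of Theorems~\ref{Thm: De Giorgi}, \ref{Thm: Resolvent}, and~\ref{Thm: Uhlenbeck}}
\label{Sec: Proofs}

\begin{proof}[Proof of Theorem~\ref{Thm: De Giorgi}]
Choose $\beta$ with $d / p < - \beta < (d - 2) / 2$, and let $C$ be the field from Proposition~\ref{Prop: Anisotropic}. Its homogeneous solution is an eigenfunction of $T_C$ with eigenvalue $2^{- \beta} > 2^{d / p}$. Proposition~\ref{Prop: Approximation} provides a two-valued $\nu$ and a non-zero $u \in \cV$ with $T_{\nu \Id} u = \lambda u$ and $\lvert \lambda \rvert > 2^{d / p}$.

Since $\nu(2 x) = \nu(x)$, the range of $T_{\nu \Id}$ consists of $\nu \Id$-solutions. Thus $P_{\nu \Id} u = u$ and
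\begin{align*}
 u (x / 2) = \lambda u (x) \qquad (x \in B).
\end{align*}
This relation extends $u$ to $\IR^d$, and by scaling the extension is a weak solution of~\eqref{Eq: Stokes} with some pressure $\pi \in \L^2_{\loc}(\IR^d)$. Moreover, $u$ does not vanish identically on $\Omega$, and
\begin{align*}
 \int_{2^{- i} \Omega} \lvert u \rvert^p \, \d x = (2^{- d} \lvert \lambda \rvert^p)^i \int_{\Omega} \lvert u \rvert^p \, \d x \qquad (i \geq 0).
\end{align*}
The sum over $i \geq i_0$ diverges for every $i_0$. The real or the imaginary part of $(u , \pi)$ is the desired solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Resolvent}]
Let $\IP$ be the Helmholtz projection, which is bounded on $\L^s(\IR^d)$ for all $1 < s < \infty$. As $A$ is self-adjoint, by duality we may assume $p > 2^* := 2 d / (d - 2)$. Fix $q \in (2^* , p)$, and let $\nu$, $u$, and $\pi$ be as in the preceding proof for the exponent $q$.

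On the annulus $\mathcal{A} := \{ r_0 < \lvert x \rvert < 1 \}$ we have $\nu = 1$, so $u$ and $\pi$ are smooth there. Let $\chi \in \C_c^{\infty}(B)$ equal one near $\{ \lvert x \rvert \leq r_0 \}$. The function $\nabla \chi \cdot u = \dv (\chi u)$ belongs to $\C_c^{\infty}(\mathcal{A})$ and has mean zero. By Bogovski\u{\i}'s construction~\cite[Sec.~III.3]{Galdi} it is the divergence of a field $b \in \C_c^{\infty}(\mathcal{A})$. Then $v := \chi u - b$ is solenoidal, $v \notin \L^q$, and
\begin{align*}
 f := - \dv (\nu \cE v) + \nabla (\chi \pi) \in \C_c^{\infty}(\mathcal{A}).
\end{align*}
Thus $A v = \IP f$.

Suppose that $R := (\lambda + A)^{-1} \IP$ is bounded on $\L^p$. It is also bounded from $\L^2$ into $\L^2 \cap \L^{2^*}$. As in Davies~\cite{Davies}, we iterate these bounds. By interpolation, $R$ maps $\L^s$ into $\L^{s_+}$ for $2 \leq s < p$, where
\begin{align*}
 \frac{1}{s_+} - \frac{1}{p} = \frac{1 / 2^* - 1 / p}{1 / 2 - 1 / p} \Big( \frac{1}{s} - \frac{1}{p} \Big).
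\end{align*}
We have $v = \lambda R v + R f$ and $R f \in \L^2 \cap \L^p$. So $v \in \L^s$ implies $v \in \L^{s_+}$. Starting from $s = 2$, we obtain $v \in \L^s$ for all $2 \leq s < p$. This contradicts $v \notin \L^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Uhlenbeck}]
It suffices to treat $d = 2 k$. In higher dimensions one lets the solution be independent of the additional variables and sets the additional components equal to zero.

Let $w_1$, $\mu_1$, $s_1$, and $c$ be as in Proposition~\ref{Prop: Profile}. Let $Z^j$ be the space of real $\mathrm{O}(k) \times \mathrm{O}(k)$-invariant functions in $\H^j(\IS)$ with mean zero, and let $Z^j_{\perp}$ be the subspace of those that are $\L^2$-orthogonal to $z$. On a suitable great circle we have $z = \cos 2 \vartheta$, with $\vartheta$ the arc length. By Sobolev's embedding and Whitney's theorem on even functions~\cite{Whitney}, we can thus fix $j$ so large that $Z^j$ embeds continuously into $\C^4([-1 , 1])$. Consider the smooth map
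\begin{align*}
 \Psi : \IR \times \IR \times Z^{j + 4}_{\perp} \to Z^j, \qquad \Psi(\eps , t , \psi) := \Pi_0 \Phi \big( 1 + \eps \mu_1 + t z^2 , \tfrac{z}{2} + \psi \big),
\end{align*}
where $\Pi_0$ subtracts the mean value over $\IS$. We have $\Psi(0 , 0 , 0) = 0$, and the derivative of $\Psi$ at this point is
\begin{align*}
 (\eps , t , \psi) \mapsto \Pi_0 \Big[ 4 \gamma \eps \dot \mu_1 + 8 \gamma t z (1 - z^2) - \frac{1}{2 k} (\Delta_{\IS} + 4 k) \Delta_{\IS} \psi \Big].
\end{align*}
The number $4 k$ is the eigenvalue of $- \Delta_{\IS}$ on spherical harmonics of degree two, and the invariant ones among them are the multiples of $z$. Hence $(\Delta_{\IS} + 4 k) \Delta_{\IS}$ is an isomorphism from $Z_{\perp}^{j + 4}$ onto $Z_{\perp}^j$. Since $z (1 - z^2)$ is not orthogonal to $z$, the derivative with respect to $(t , \psi)$ is invertible. The implicit function theorem gives a smooth curve $(t(\eps) , \psi(\eps))$ through $(0 , 0)$ with $\Psi(\eps , t(\eps) , \psi(\eps)) = 0$.

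Let $\varphi_1$ be the even function with mean zero on $\IS$ and $2 \varphi_1^{\prime} = w_1$. By parity it is orthogonal to $z$. By~\eqref{Eq: Ansatz} and~\eqref{Eq: Linearized}, the derivative of $\Psi$ annihilates $(1 , 0 , \varphi_1)$. Consequently, $t(\eps) = O(\eps^2)$ and $\psi(\eps) = \eps \varphi_1 + O(\eps^2)$.

Put $\mu := 1 + \eps \mu_1 + t(\eps) z^2$ and $\varphi := z / 2 + \psi(\eps)$, and fix $\eps > 0$ small. Then $\Phi(\mu , \varphi)$ is the constant $4 c \eps + O(\eps^2) \neq 0$, and $\varphi$ is smooth by elliptic regularity. Let $u$ be the field~\eqref{Eq: Ansatz} divided by $\lvert J \rvert = \sqrt{2 k}$. It is Lipschitz continuous and solenoidal. By Lemma~\ref{Lem: Reduction}, it solves $\dv (\mu \cE u) = \nabla \pi$ with a pressure that has a logarithmic singularity at the origin.

It remains to express $\mu$ through the shear rate $\varsigma(z) := \lvert \cE u \rvert$. By~\eqref{Eq: Strain} and the remark preceding it,
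\begin{align*}
 \varsigma = 1 + \eps s_1 + O(\eps^2) \quad \text{and} \quad \mu \varsigma = 1 + \eps (\mu_1 + s_1) + O(\eps^2) \qquad \text{in } \C^1([-1 , 1]).
\end{align*}
For small $\eps$, both functions therefore have strictly positive derivative on $[-1 , 1]$, by~\eqref{Eq: Linearized}. The relation
\begin{align*}
 S(\varsigma(z)) := \mu(z) \varsigma(z)
\end{align*}
defines a smooth function $S$ with $S^{\prime} > 0$ on the compact interval $I := \varsigma([-1 , 1])$. If $\eps$ is small enough, then $I \subset (1 - \tau , 1 + \tau)$ and $(1 - \tau)^{p - 1} < S < (1 + \tau)^{p - 1}$ on $I$. Thus $S$ extends to a smooth function on $(0 , \infty)$ with $S^{\prime} > 0$ and $S(s) = s^{p - 1}$ for $\lvert s - 1 \rvert \geq \tau$.

With $\nu(s) := S(s) / s$ we have $\nu(\lvert \cE u \rvert) = \mu$, so that $(u , \pi)$ solves~\eqref{Eq: Nonlinear}. Finally, $\lvert \cE u \rvert = \varsigma(z)$ is homogeneous of degree zero and not constant. It has no continuous representative near the origin.
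\end{proof}

\end{document}
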